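# Local Search Does Better: Maximizing Monotone Submodular+Supermodular Functions

Claude

*Autonomous unpublished manuscript*

## Abstract

We study constrained maximization of a BP function $h=f+g$, where $f$ is monotone submodular with curvature $\kappa_f$ and $g$ is monotone supermodular with curvature $\kappa^g$. We improve both guarantees of Bai and Bilmes.

For any fixed number $p$ of arbitrary matroids, we give a deterministic polynomial-time algorithm with guarantee
$$\frac{1-\kappa^g}{\frac{p+1}{2}+(\kappa_f-\kappa^g)^++\epsilon}.$$
Its special cases are already new: a $(\frac{p+1}{2}+\epsilon)$-approximation for weighted $p$-matroid intersection, and a $(\frac{p+3}{2}+\epsilon)$-approximation for monotone submodular objectives. The submodular ratio improves on the best known one for every $p\ge4$. The proof rests on a new exchange lemma that carries Berman's squared-weight local search over to general matroids.

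For a cardinality constraint or a single matroid, we obtain the optimal guarantee $\min\{1-\kappa_f/e,\,1-\kappa^g\}-\epsilon$ using only an oracle for the sum $h$. Earlier algorithms with this guarantee need the decomposition.

## 1 Introduction

The greedy algorithm is the standard tool for maximizing a set function with diminishing returns [4, 8]. Bai and Bilmes [1] showed that it keeps a guarantee when elements can also complement one another. They considered

$$\textbf{Problem 1.}\qquad \max_{X\in\mathcal C}\ h(X):=f(X)+g(X).$$

Here $f$ and $g$ are normalized, non-decreasing functions on a ground set $V$ of size $n$, with $f$ submodular and $g$ supermodular. The family $\mathcal C$ consists of the common independent sets of matroids $\mathcal M_1,\dots,\mathcal M_p$, given by independence oracles. A cardinality constraint is a special case of $p=1$. We assume that all singletons are feasible and let $X^*$ be an optimal set. We write $h(B|A)=h(A\cup B)-h(A)$, $A+v=A\cup\{v\}$, $A-v=A\setminus\{v\}$ and $x^+=\max(x,0)$.

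The *curvatures* $\kappa_f,\kappa^g\in[0,1]$ are the least numbers such that, for all $v\in V$,
$$f(v|V-v)\ge(1-\kappa_f)f(v),\qquad g(v)\ge(1-\kappa^g)\,g(v|V-v).$$

Table 1 compares the guarantees of [1] with ours. Under $p$ matroids we roughly halve the denominator. Under a cardinality constraint we reach the hardness bound while querying only $h$, which is all that the greedy algorithm uses.

| | Bai and Bilmes [1] | this paper | hardness |
|---|---|---|---|
| cardinality, oracle for $h$ | $\frac1{\kappa_f}[1-e^{-(1-\kappa^g)\kappa_f}]$ | $\min\{1-\frac{\kappa_f}e,1-\kappa^g\}-\epsilon$ | $\min\{1-\frac{\kappa_f}e,1-\kappa^g\}+\epsilon$ |
| $p$ matroids, oracles for $f,g$ | $\frac{1-\kappa^g}{p+(1-\kappa^g)\kappa_f}$ | $\frac{1-\kappa^g}{\frac{p+1}2+(\kappa_f-\kappa^g)^++\epsilon}$ | $\frac{(4+\epsilon)(1-\kappa^g)}{p}$, $p$ large |

*Table 1: Guarantees and hardness for BP maximization.*

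### 1.1 Applications

**Matching with side constraints.** The generalized matching problems in [1] start from two partition matroids. Further quotas or structural requirements add a few more, so explicit bounds for small $p$ matter.

**Objectives observed as a whole.** A measured score may reflect both redundancy and complementarity without revealing how much of each. Narang et al. [12] call this monolithic feedback. We show that, offline and under one matroid, it costs nothing in the approximation factor.

### 1.2 Approach, and Related Studies

In this subsection, ratios for $p$ matroids are written as numbers greater than one.

**Several matroids.** Lee, Sviridenko and Vondrák [10] obtained $p-1+\epsilon$ for modular objectives and $p+\epsilon$ for monotone submodular ones. Singer and Thiery [13] reached $(p+1)/(2\ln2)$ in the modular case. Feldman and Ward [6] improved this to $(p+1)\ln 2+\epsilon$, and obtained $0.819p+O(\sqrt p)$ in the submodular case.

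The closest earlier result is the $p/2+o(p)$ submodular ratio of Singer and Thiery [14]. Its lower-order term grows with $p$, and they ask for a matching guarantee at small $p$. We replace that term by $3/2+\epsilon$, and by $1/2+\epsilon$ for modular objectives. Unlike [6, 13, 14], we do not treat matroid parity.

**Very many matroids.** Hajiaghayi and Mittal [9] recently obtained $(1/4+\epsilon)p$ for modular objectives when $p$ is sufficiently large in terms of $\epsilon$. They also proved that the constant $1/4$ is optimal. Applied to the weights $f(v|V-v)+g(v)$, their algorithm finds a set of value about
$$\tfrac4p\big[(1-\kappa_f)f(X^*)+(1-\kappa^g)g(X^*)\big].$$
This guarantees no share of $f(X^*)$ when $\kappa_f=1$.

**Squared weights.** Berman [2] obtained $(p+1)/2+\epsilon$ for weighted $p$-set packing by local search on the sum of squared weights. Ward [16] obtained $(p+3)/2+\epsilon$ for submodular objectives, using rounded marginal gains along an ordering as weights. These methods apply to $p$-exchange systems [5, 16], which cover strongly base orderable matroids but not general ones.

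Our first algorithm uses Berman's potential and charging inequality together with Ward's weights. The new ingredients are Lemmas 3.2 and 3.3, which remove the need for a conflict graph.

**One matroid.** With separate oracles for $f$ and $g$, the guarantee $\min\{1-\kappa_f/e,1-\kappa^g\}$ is known. For cardinality constraints it is due to Liu et al. [11], as corrected in [12]. Up to $\epsilon$, it also follows from Sviridenko, Vondrák and Ward [15].

With an oracle for $h$ alone, the bounds known to us are those of [1] and $1-\max\{\kappa_f,\kappa^g\}$, which follows from [15] as noted in [1]. We improve on both whenever $0<\kappa^g<\kappa_f$. Our second algorithm uses the potential of Filmus and Ward [7], with a modular term split off as in [15]. The new step is to compute a suitable modular term from $h$ alone (Lemma 3.1).

**Discussion.** Our $p$-matroid bound improves on [1] for all $p\ge2$, and on [6, 10, 13, 14] for all $p\ge4$. It does not supersede [9]. When $p$ is large enough for that result to apply, one should run both algorithms and keep the better output, and our gain over [14] is then in the lower-order term only.

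## 2 Approximation Algorithms for BP Maximization

Let $W=\max_v h(v)$. We assume $W>0$, since otherwise $h\equiv0$ or $\kappa^g=1$, and the guarantees are trivial. Following [1], define
$$\hat g(X)=\sum_{v\in X}g(v),\qquad u(X)=f(X)+\hat g(X).$$
The function $u$ is normalized, monotone and submodular, and $u\le h$.

**SquareSearch.** This algorithm has an integer parameter $t\ge1$ and an accuracy $\epsilon\in(0,1)$. It keeps a feasible set $S$ as an ordered list. Let $\mathrm{pred}(v)$ be the set of elements before $v$ in the list, and let $\delta=W/\lceil n/\epsilon\rceil$. For $v\in S$ put
$$b(v)=u(v|\mathrm{pred}(v)),\qquad w(v)=\delta\lfloor b(v)/\delta\rfloor,\qquad \Phi(S)=\sum_{v\in S}w(v)^2 .$$
We extend $b$ and $w$ additively to subsets of $S$, so $w(S)\le b(S)=u(S)$.

A *move* $(Z,Q)$ consists of a set $Z\subseteq S$ with $|Z|\le1$ and a feasible list $Q$ of at most $t$ elements of $V\setminus S$. For each $i$, let $R_i\subseteq S\setminus Z$ minimize $\sum_{v\in R_i}w(v)^2$ subject to $(S\setminus(Z\cup R_i))\cup Q$ being independent in $\mathcal M_i$. The matroid greedy algorithm in $\mathcal M_i/Q$ finds such a set. The move deletes $Z\cup R_1\cup\dots\cup R_p$ from the list and appends $Q$. The result is feasible.

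> **Algorithm 1: SquareSearch**
> 1. Start with the list $S=(v)$, where $h(v)=W$.
> 2. While some move strictly increases $\Phi$, with weights recomputed for the new list, apply it.
> 3. Return $S$.

**SumSearch.** This algorithm is for $p=1$ and queries only $h$. Let $1/\epsilon\ge2$ be an integer. Given guesses $c,\beta>0$ for the two curvatures, put
$$\ell(v)=\frac{\beta(1-c)\,h(v)+c(1-\beta)\,h(v|V-v)}{c+\beta-c\beta},\qquad \ell(X)=\sum_{v\in X}\ell(v),\qquad q=h-\ell .$$
Let $A[x]$ be a random subset of $A$ that contains each element independently with probability $x$. Define
$$\Psi(A)=\ell(A)+\int_0^1\frac{e^{x-1}}{x}\,\mathbb E\,q(A[x])\,dx .$$
For $v\notin A$ this gives
$$\Psi(v|A)=\ell(v)+\int_0^1e^{x-1}\,\mathbb E\,q(v|A[x])\,dx.\tag{1}$$
We estimate (1) by averaging $\Theta(n^2\epsilon^{-4}\log(n/\epsilon))$ fresh samples, with $x$ uniform in $[0,1]$. Let $\eta=\epsilon W/n$.

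> **Algorithm 2: SumSearch**
> 1. For each $(c,\beta)\in\{\epsilon,2\epsilon,\dots,1\}\times\{\epsilon,2\epsilon,\dots,1-\epsilon\}$:
>    - Start from any base $S$.
>    - While there is a base $S-s+v$, with $s\in S$ and $v\notin S$, for which the estimate of $\Psi(v|S-s)$ exceeds that of $\Psi(s|S-s)$ by more than $\eta/2$, move to it. Make at most $4n^2/\epsilon^2$ swaps.
> 2. Among the final bases, return one with the largest value of $h$.

## 3 Analysis of Approximation Algorithms for BP Maximization

### 3.1 Curvature Inequalities

For $v\notin A$, the definitions give
$$\begin{aligned}(1-\kappa_f)f(v)&\le f(v|V-v)\le f(v|A)\le f(v),\\ (1-\kappa^g)g(v|V-v)&\le g(v)\le g(v|A)\le g(v|V-v).\end{aligned}\tag{2}$$
Summing along a chain gives
$$f(X)\le\sum_{v\in X}f(v),\qquad g(X)\le\sum_{v\in X}g(v|V-v),\qquad (1-\kappa^g)g(X)\le\hat g(X)\le g(X).\tag{3}$$

The next lemma shows that $\ell$ can stand in for the unknown modular part of $h$.

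**Lemma 3.1.** *If $c\in[\kappa_f,1]$ and $\beta\in[\kappa^g,1]$ are positive, then for every $v$,*
$$(1-c)f(v)+(1-\beta)g(v|V-v)\ \le\ \ell(v)\ \le\ f(v|V-v)+g(v).$$

*Proof.* Let $D=c+\beta-c\beta$, so that $D=\beta+c(1-\beta)=\beta(1-c)+c$. The contribution of $f$ to $\ell(v)$ is a convex combination of $(1-c)f(v)$ and $f(v|V-v)$, with coefficients $\beta/D$ and $c(1-\beta)/D$. The contribution of $g$ is a convex combination of $(1-\beta)g(v|V-v)$ and $g(v)$, with coefficients $c/D$ and $\beta(1-c)/D$. By (2), the first term of each pair is at most the second. ∎

### 3.2 Theoretical Guarantees for SquareSearch

#### 3.2.1 An exchange property

The *nullity* of a set in a matroid is $\nu(X)=|X|-\mathrm{rank}(X)$. It vanishes exactly on independent sets. It is supermodular, so
$$\nu(B\cup T)-\nu(B)\ge\nu(A\cup T)-\nu(A)\qquad\text{if }A\subseteq B\text{ and }T\cap B=\emptyset.\tag{4}$$
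For a sequence $s_1,\dots,s_d$, write $S_m=\{s_1,\dots,s_m\}$.

**Lemma 3.2.** *Let $S_d$ be independent in a matroid and fix $j\in\{1,\dots,d\}$. Let $P$ be disjoint from $S_d$, with $S_{j-1}\cup P$ independent. For $T\subseteq P$ and $j\le m\le d$, put*
$$E_m(T)=\nu(S_m\cup P)-\nu\big(S_m\cup(P\setminus T)\big)-\nu\big((S_m-s_j)\cup T\big).$$
*Then $E_m(T)\ge0$. If $S_j\cup P$ is dependent, there is an element $o\in P$ such that $E_m(T)\ge1$ for all $j\le m\le d$ and all $T\subseteq P$ containing $o$.*

*Proof.* See Appendix A.

Taking $T=\{o\}$ and $m\in\{j,d\}$ recovers a form of Brualdi's symmetric exchange property [3]. The lemma says more: one element $o$ works for every prefix and every superset $T$. The choices made in different matroids can therefore be merged.

**Lemma 3.3.** *Let $S_d$ and $O$ be disjoint common independent sets of $p$ matroids with nullities $\nu_1,\dots,\nu_p$. Then $O$ has a partition into possibly empty sets $T_0,T_1,\dots,T_d$ such that:*

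1. *$S_d\cup T_0$ is a common independent set;*
2. *for $j\ge1$, $|T_j|\le p$ and $S_{j-1}\cup T_j$ is a common independent set;*
3. *for every $1\le m\le d$,*
$$\sum_{j=1}^m\Big(|T_j|+\sum_{i=1}^p\nu_i\big((S_m-s_j)\cup T_j\big)\Big)\le pm .$$

*Proof.* See Appendix B.

#### 3.2.2 Multiple matroid constraints

Let $\alpha=\frac12\big(p+\lceil p/t\rceil\big)$. Thus $\alpha\ge1$, and $\alpha=\frac{p+1}2$ when $t=p$.

**Lemma 3.4.** *SquareSearch runs in time $p\,n^{t+O(1)}\epsilon^{-2}$. For every $O\in\mathcal C$, its output $S$ satisfies*
$$u(O|S)\le\alpha\, b(S\setminus O)+\epsilon\,u(S).$$

*Proof.* See Appendix C.

**Theorem 3.5 (Guarantee for $p$ matroids).** *For every $O\in\mathcal C$ and every $\lambda\in[0,\kappa_f]$, the output $S$ of SquareSearch satisfies*
$$(\alpha+\lambda+\epsilon)\,h(S)\ge(1-\kappa_f+\lambda)f(O)+(1-\kappa^g)g(O).$$
*In particular, for $t=p$,*
$$h(S)\ge\frac{1-\kappa^g}{\frac{p+1}2+(\kappa_f-\kappa^g)^++\epsilon}\;h(X^*).$$

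*Proof.* See Appendix D.

Since $(\kappa_f-\kappa^g)^+\le(1-\kappa^g)\kappa_f$, the curvature term in the denominator is also never larger than in [1]. Four special cases are worth recording.

1. If $\kappa_f=\kappa^g=0$, we get a $(\frac{p+1}2+\epsilon)$-approximation for weighted $p$-matroid intersection.
2. If $g=0$, the ratio is $\frac{p+1}2+\kappa_f+\epsilon\le\frac{p+3}2+\epsilon$ for monotone submodular maximization.
3. If $\kappa_f\le\kappa^g$, the guarantee is $2(1-\kappa^g)/(p+1+2\epsilon)$ and does not depend on $\kappa_f$.
4. If $t$ is constant, the running time is polynomial even when $p$ is part of the input, and $\alpha\le(1+\frac1t)\frac p2+\frac12$.

### 3.3 Theoretical Guarantee for SumSearch

**Theorem 3.6 (Guarantee for a cardinality constraint or one matroid).** *SumSearch runs in time polynomial in $n$ and $1/\epsilon$, and accesses the objective only through $h$. For any BP decomposition $h=f+g$, its output $\hat X$ satisfies, with probability at least $1-\epsilon$,*
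$$h(\hat X)\ge\Big(\min\Big\{1-\frac{\kappa_f}e,\ 1-\kappa^g\Big\}-2\epsilon\Big)h(X^*).$$

*Proof.* See Appendix E.

The algorithm needs neither the decomposition nor its curvatures, so the guarantee holds for the most favorable decomposition of $h$.

## 4 Hardness

Two known results show that Theorem 3.6 is optimal. Both concern algorithms that make polynomially many value queries under a cardinality constraint, and both hold for every $\epsilon>0$.

- No such algorithm achieves $1-c/e+\epsilon$ on all monotone submodular functions of curvature at most $c$ [15].
- No such algorithm achieves $1-\beta+\epsilon$ on all monotone supermodular functions of curvature $\beta$ [1].

Both families lie in the class of BP functions with $\kappa_f\le c$ and $\kappa^g\le\beta$. Hence $\min\{1-c/e,1-\beta\}$ cannot be exceeded on that class, even with separate oracles.

For $p$ matroids, we combine the reduction of [1] with the hardness theorem of [9].

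**Theorem 4.1.** *Fix $\epsilon\in(0,1)$ and $\beta\in[0,1)$, and let $p$ be sufficiently large. Unless $\mathsf{NP}\subseteq\mathsf{BPP}$, no polynomial-time algorithm guarantees a factor $(4+\epsilon)(1-\beta)/p$ for Problem 1, even when $f=0$ and $\kappa^g=\beta$.*

*Proof.* See Appendix F.

Theorem 3.5 is therefore within a factor $2+o(1)$ of the best possible as $p\to\infty$. We leave open whether $(4-o(1))(1-\kappa^g)/p$ is attainable for all $\kappa_f$.

## 5 Numerical Comparison

We ran no experiments. Table 2 evaluates the proved guarantees, with $\epsilon$ suppressed. In the last row, the algorithm of [10] is applied to $u$.

| constraint | $(\kappa_f,\kappa^g)$ | [1] | best earlier closed-form bound | this paper |
|---|---|---|---|---|
| cardinality, oracle for $h$ | $(1,0.4)$ | 0.451 | 0.451 [1] | 0.600 |
| $p=4$ | $(0,0)$ | 0.250 | 0.333 [10] | 0.400 |
| $p=10$ | $(0,0)$ | 0.100 | 0.131 [6] | 0.182 |
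| $p=5$ | $(1,0)$ | 0.167 | 0.200 [10] | 0.250 |
| $p=5$ | $(1,0.4)$ | 0.107 | 0.120 [10] | 0.167 |

*Table 2: Guaranteed fraction of the optimum.*

## Appendix A: Proof of Lemma 3.2

Write $s=s_j$ and $A_m=S_m-s$ for $j\le m\le d$. These sets are independent and increasing, and $A_j=S_{j-1}$. Applying (4) to $A_m\subseteq S_m\cup(P\setminus T)$ gives $E_m(T)\ge0$.

Now suppose that $S_j\cup P$ is dependent. Then $A_j\cup P$ spans $s$.

**Choice of $o$.** Put $C_{j-1}=P$. For $m=j,\dots,d$, let $C_m$ be an inclusion-minimal subset of $C_{m-1}$ such that $A_m\cup C_m$ spans $s$. Such a subset exists because the sets $A_m$ increase. Since $S_d$ is independent, $C_d$ is nonempty. Choose any $o\in C_d$. Then $o\in C_m$ for every $m$.

Fix $m$ and a set $T\subseteq P$ containing $o$. Write $A=A_m$ and $C=C_m$. Minimality of $C$ has two consequences.

- The set $A\cup C$ is independent. Otherwise one of its circuits would contain an element of $C$, which could be deleted without changing the span.
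- The unique circuit of $(A+s)\cup C$ contains $s$ and all of $C$.

That circuit contains $o\in T$, so
$$\nu\big((A+s)\cup C\big)=1,\qquad \nu\big((A+s)\cup(C\setminus T)\big)=0.\tag{5}$$

**Adding $T$ in two stages.** Let $B=S_m\cup(P\setminus T)$. First add $T\cap C$ to $B$. Since $B\supseteq(A+s)\cup(C\setminus T)$, (4) and (5) show that the nullity rises by at least $1$.

Next add $T\setminus C$. The current set contains the independent set $A\cup(T\cap C)$. By (4), the nullity rises by at least
$$\nu(A\cup T)-\nu\big(A\cup(T\cap C)\big)=\nu(A\cup T).$$
The final set is $S_m\cup P$. Hence $\nu(S_m\cup P)-\nu(B)\ge1+\nu(A\cup T)$, which is $E_m(T)\ge1$. ∎

## Appendix B: Proof of Lemma 3.3

We build sets $O=P_0\supseteq P_1\supseteq\dots\supseteq P_d$ such that each $S_j\cup P_j$ is independent in all $p$ matroids. This holds for $j=0$.

Given $P_{j-1}$, let $J_j$ be the set of indices $i$ for which $S_j\cup P_{j-1}$ is dependent in the $i$th matroid. For each $i\in J_j$, apply Lemma 3.2 in that matroid with $P=P_{j-1}$ to obtain an element $o_{j,i}$. Put
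$$T_j=\{o_{j,i}:i\in J_j\},\qquad P_j=P_{j-1}\setminus T_j .$$
By Lemma 3.2, for every $i$ and every $m\ge j$,
$$\nu_i(S_m\cup P_{j-1})-\nu_i(S_m\cup P_j)\ \ge\ \nu_i\big((S_m-s_j)\cup T_j\big)+\mathbf 1_{\{i\in J_j\}}.\tag{6}$$
We have $\nu_i(S_j\cup P_{j-1})=\mathbf 1_{\{i\in J_j\}}$. So (6) with $m=j$ gives $\nu_i(S_j\cup P_j)=0$, and the construction continues.

Set $T_0=P_d$, which gives property 1. Property 2 holds because $|T_j|\le|J_j|\le p$ and $T_j\subseteq P_{j-1}$.

For property 3, fix $m$ and sum (6) over $j=1,\dots,m$. The left side telescopes to $\nu_i(S_m\cup O)$, which is at most $m$ because $O$ is independent. Summing over $i$ and using $|T_j|\le|J_j|$ completes the proof. ∎

## Appendix C: Proof of Lemma 3.4

**Running time.** The quantity $\Phi/\delta^2$ is a non-negative integer, is at most $n\lceil n/\epsilon\rceil^2$, and increases in every iteration. Each iteration examines $n^{t+O(1)}$ moves, and each move needs $p$ matroid greedy computations. This gives the stated bound.

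Initially $\Phi=W^2$, so the output satisfies $u(S)\ge w(S)\ge\sqrt{\Phi(S)}\ge W$. Hence
$$n\delta\le\epsilon W\le\epsilon\,u(S).\tag{7}$$

**Local optimality.** Consider a move $(Z,Q)$ at the output $S$, with $Q=(o_1,o_2,\dots)$. Define
$$y(o_l)=\delta\big\lfloor u\big(o_l\,\big|\,S\cup\{o_1,\dots,o_{l-1}\}\big)/\delta\big\rfloor .$$
Then $y(Q):=\sum_{o\in Q}y(o)\ge u(Q|S)-|Q|\delta$.

After the move, each surviving element of $S$ has a subset of its old predecessors. By submodularity of $u$, its weight does not fall. For the same reason, each $o\in Q$ receives weight at least $y(o)$. The move does not increase $\Phi$, so
$$\sum_{o\in Q}y(o)^2\le\sum_{v\in Z}w(v)^2+\sum_{i=1}^p\sum_{v\in R_i}w(v)^2.\tag{8}$$
Each $R_i$ is a minimizer. So (8) remains true if $R_i$ is replaced by any subset of $S\setminus Z$ whose deletion makes $(S\setminus Z)\cup Q$ independent in $\mathcal M_i$.

**The moves to be tested.** Let $I=S\cap O$. Enumerate $S\setminus O$ as $s_1,\dots,s_d$ in non-increasing order of $w$, and put $a_j=w(s_j)$. This order need not be the list order. Apply Lemma 3.3 to $S_d=S\setminus O$ and $O\setminus S$ in the contracted matroids $\mathcal M_i/I$, whose nullities we denote by $\nu_i$.

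For $j\ge1$, split $T_j$ into at most $\lceil p/t\rceil$ groups of size at most $t$, and order each group arbitrarily. Split $T_0$ into singleton groups. If $o\in T_0$, then $S+o\in\mathcal C$, so (8) for the move $(\emptyset,(o))$ gives $y(o)=0$.

Let $Q$ be a group of $T_j$ with $j\ge1$, and fix $i$. In $\mathcal M_i/I$, start from the independent set $S_{j-1}\cup Q$. Scan $s_{j+1},\dots,s_d$ in order, keeping each element that preserves independence. Let $R_{Q,i}$ be the set of rejected elements. Then $(S\setminus(R_{Q,i}+s_j))\cup Q$ is independent in $\mathcal M_i$.

For $m\ge j$, the set held after the scan reaches $s_m$ is a basis of $(S_m-s_j)\cup Q$. Therefore
$$|R_{Q,i}\cap S_m|=\nu_i\big((S_m-s_j)\cup Q\big)\quad(m\ge j),\qquad R_{Q,i}\cap S_m=\emptyset\quad(m<j).$$
The groups are disjoint and $S_m-s_j$ is independent, so repeated use of (4) gives
$$\sum_{Q\subseteq T_j}|R_{Q,i}\cap S_m|\le\nu_i\big((S_m-s_j)\cup T_j\big)\qquad(m\ge j).\tag{9}$$
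Here and below, a sum over $Q\subseteq T_j$ runs over the groups of $T_j$.

**Total cost of the deletions.** Put $a_{d+1}=0$ and $\Delta_m=a_m-a_{m+1}\ge0$. Then $a_j=\sum_{m\ge j}\Delta_m$, and $w(R)=\sum_m\Delta_m|R\cap S_m|$ for every $R\subseteq S_d$. By (9) and property 3 of Lemma 3.3,
$$\sum_{j=1}^d\Big(|T_j|a_j+\sum_{Q\subseteq T_j}\sum_{i=1}^pw(R_{Q,i})\Big)\le\sum_{m=1}^d\Delta_m\,pm=p\,w(S\setminus O).\tag{10}$$

**Charging.** This step follows Berman [2]. Every element of $R_{Q,i}$ has weight at most $a_j$. So (8) for the move $(\{s_j\},Q)$ gives
$$\sum_{o\in Q}y(o)^2\le a_j\Big(a_j+\sum_iw(R_{Q,i})\Big).$$
If $a_j>0$, the inequality $2y\le a_j+y^2/a_j$ yields
$$2y(Q)\le|Q|a_j+a_j+\sum_iw(R_{Q,i}).\tag{11}$$
If $a_j=0$, then $y$ vanishes on $Q$ and (11) holds as well.

Sum (11) over all groups of $T_1,\dots,T_d$ and apply (10). Each $T_j$ has at most $\lceil p/t\rceil$ groups and $y$ vanishes on $T_0$, so
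$$2y(O\setminus S)\le\big(p+\lceil p/t\rceil\big)\,w(S\setminus O)\le2\alpha\,b(S\setminus O).$$
The groups partition $O\setminus S$. By submodularity of $u$ and (7),
$$u(O|S)\le\sum_Qu(Q|S)\le y(O\setminus S)+n\delta\le\alpha\,b(S\setminus O)+\epsilon\,u(S).\qquad∎$$

## Appendix D: Proof of Theorem 3.5

Let $I=S\cap O$. For $v\in S$, put $b_f(v)=f(v|\mathrm{pred}(v))$, so that $b(v)=b_f(v)+g(v)$ and $b_f(S)=f(S)$. We bound $f(O)$ in two ways.

The first bound is the curvature argument of [4]. By (2),
$$f(S\cup O)-f(O)=\sum_{v\in S\setminus O}f\big(v\,\big|\,O\cup\mathrm{pred}(v)\big)\ge(1-\kappa_f)\,b_f(S\setminus O).$$
Since $f(S\cup O)=b_f(S)+f(O|S)$, this gives
$$f(O)\le f(O|S)+b_f(I)+\kappa_f\,b_f(S\setminus O).\tag{12}$$

For the second bound, (2) gives $f(O|S)\ge(1-\kappa_f)\sum_{v\in O\setminus S}f(v)$ and $b_f(I)\ge(1-\kappa_f)\sum_{v\in I}f(v)$. With (3),
$$(1-\kappa_f)f(O)\le f(O|S)+b_f(I).\tag{13}$$

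Take the convex combination of (12) and (13) with weight $\lambda/\kappa_f$ on (12). If $\kappa_f=0$, use (13) alone. Adding $\hat g(O)=\hat g(O\setminus S)+\hat g(I)$ and using $b_f\le b$, we obtain
$$(1-\kappa_f+\lambda)f(O)+\hat g(O)\le u(O|S)+b(I)+\lambda\,b(S\setminus O).$$
By Lemma 3.4 and $\alpha\ge1$, the right side is at most $(\alpha+\lambda+\epsilon)u(S)$. The first claim follows from $u\le h$ and $\hat g(O)\ge(1-\kappa^g)g(O)$.

For the second claim, take $O=X^*$ and $\lambda=(\kappa_f-\kappa^g)^+$. Then $1-\kappa_f+\lambda\ge1-\kappa^g$. ∎

## Appendix E: Proof of Theorem 3.6

The cap on the number of swaps makes every run polynomial. If $\kappa^g\ge1-\epsilon$, there is nothing more to prove. Otherwise, consider a run with
$$\kappa_f\le c\le\kappa_f+\epsilon,\qquad \kappa^g\le\beta\le\min\{\kappa^g+\epsilon,\,1-\epsilon\}.$$

For the analysis only, put $\hat q=u-\ell$. This function is submodular, and it is monotone by Lemma 3.1 and (2). By (2) and (3), for $v\notin A$,
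$$q(v|A)\ge\hat q(v|A)\ge0,\qquad q(A)\ge\hat q(A).\tag{14}$$

**Convergence.** We have $\ell(v)\ge0$ and
$$\ell(v)+q(v|A)=h(v|A)\le f(v)+\frac{g(v)}{1-\beta}\le \frac W\epsilon .$$
So every sample used to estimate (1) lies in $[0,W/\epsilon]$, and $0\le\Psi\le nW/\epsilon$.

The run makes $O(n^4/\epsilon^2)$ estimates. By Hoeffding's inequality and a union bound, all of them are within $\eta/8$ of their true values with probability at least $1-\epsilon$. Assume this event. Each swap then raises $\Psi$ by more than $\eta/4$, so the cap is not reached. At the final base $S$, no swap raises $\Psi$ by more than $\eta$.

**The local optimum.** By monotonicity, we may take $O=X^*$ to be a base. By Brualdi's theorem [3], there is a bijection $\pi:O\to S$ that fixes $S\cap O$ pointwise and makes every $S-\pi(o)+o$ a base. Hence
$$\sum_{o\in O}\Psi(o|S-\pi(o))\le\sum_{s\in S}\Psi(s|S-s)+n\eta.\tag{15}$$

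Let $\varphi(x)=\mathbb E\,q(S[x])$. Then $\varphi(0)=0$, $\varphi(1)=q(S)$ and $\varphi'(x)=\sum_{s\in S}\mathbb E\,q(s|(S-s)[x])$. By (1) and integration by parts,
$$\sum_{s\in S}\Psi(s|S-s)=\ell(S)+\int_0^1e^{x-1}\varphi'(x)\,dx=h(S)-\int_0^1e^{x-1}\varphi(x)\,dx.\tag{16}$$

For $A\subseteq S$ and $o\in O$, we have $o\notin A-\pi(o)$. By (14), and since $\hat q$ is monotone and submodular,
$$\sum_{o\in O}q(o|A-\pi(o))\ge\sum_{o\in O\setminus A}\hat q(o|A)\ge\hat q(O\cup A)-\hat q(A)\ge\hat q(O)-q(A).$$
Take $A=S[x]$, so that $A-\pi(o)$ is distributed as $(S-\pi(o))[x]$. Then (1) gives
$$\sum_{o\in O}\Psi(o|S-\pi(o))\ge\ell(O)+\Big(1-\frac1e\Big)\hat q(O)-\int_0^1e^{x-1}\varphi(x)\,dx.\tag{17}$$

Substituting (16) and (17) into (15) cancels the integrals and leaves
$$h(S)+\epsilon W\ge\Big(1-\frac1e\Big)u(O)+\frac1e\,\ell(O).$$
By (3) and Lemma 3.1,
$$u(O)\ge f(O)+(1-\beta)g(O),\qquad \ell(O)\ge(1-c)f(O)+(1-\beta)g(O).$$
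Since $W\le h(O)$, we conclude that
$$h(S)\ge\Big(1-\frac ce\Big)f(O)+(1-\beta)g(O)-\epsilon\,h(O).$$
The theorem follows from $c\le\kappa_f+\epsilon$, $\beta\le\kappa^g+\epsilon$ and $h(\hat X)\ge h(S)$. ∎

## Appendix F: Proof of Theorem 4.1

We use [9, Theorem 1.3]. It states that for every $\epsilon'>0$ and all sufficiently large $p$, approximating unweighted $p$-dimensional matching within a factor $p/(4+\epsilon')$ is NP-hard under randomized reductions.

Take such an instance, with $n$ edges and maximum matching size $\mu\ge1$, and assume $p>5$. Its matchings are the common independent sets of $p$ partition matroids. For $1\le K\le n-1$, define, as in [1],
$$g_K(X)=(1-\beta)|X|+\beta\,(|X|-K)^+ .$$
This function is monotone and supermodular, with curvature $\beta$.

Suppose an algorithm with the stated guarantee exists. Run it on every $g_K$, and return the largest matching among its outputs and one single edge. Consider $K=\lfloor5\mu/p\rfloor$, which is at most $n-1$. If $K=0$, the single edge already has size greater than $5\mu/p$.

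Otherwise, the optimum for $g_K$ is at least $\mu-\beta K\ge(1-5/p)\mu$. Let $X$ be the output for $g_K$. If $|X|>K$, then $|X|>5\mu/p$. If $|X|\le K$, then
$$|X|=\frac{g_K(X)}{1-\beta}\ge(4+\epsilon)\Big(1-\frac5p\Big)\frac\mu p .$$
For large $p$, every case yields a matching of size at least $(4+\epsilon/2)\mu/p$. The cited theorem with $\epsilon'=\epsilon/2$ then implies $\mathsf{NP}\subseteq\mathsf{BPP}$. ∎
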